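\documentclass[10pt,a4paper]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[a4paper,top=30mm,bottom=27mm,left=22mm,right=22mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title{Graphs without short cycles have large excess}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph with minimum degree $d\ge3$ and girth $g$ has at least $M(d,g)$ vertices, where $M(d,g)$ is the Moore bound. Earlier improvements of this bound are by small additive constants. We prove that there are absolute constants $g_0$ and $\gamma>0$ such that at least $M(d,g)+M(d,g)^{\gamma}$ vertices are needed whenever $g_0$ divides $g$. A slightly weaker bound holds for almost all even $g$. We also show that, for every fixed $d\ge3$, the excess over the Moore bound tends to infinity with the girth, and that the defect in the degree/diameter problem tends to infinity with the diameter. The last statement answers a question of Bermond and Bollob\'as from 1981. The proofs show that the spectrum of a graph close to the Moore bound is clustered in a way that integrality forbids.
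\end{abstract}

\section{Introduction}\label{sec:intro}

Let $\F_r=\{C_3,C_4,\dots,C_{2r+1}\}$. Foucaud, Krivelevich and Perarnau~\cite{fkp} studied the largest minimum degree $h(\delta,\Delta,\F_r)$ of a spanning $\F_r$--free subgraph that can be guaranteed in a graph with minimum degree $\delta$ and maximum degree $\Delta$. They found such subgraphs by mapping the host into a small graph with large degree and large girth. Perarnau and Reed~\cite{pr} then proved that $h(\Delta,\Delta,\F_r)=\Theta(\ex(K_\Delta,\F_r)/\Delta)$. What is left is the classical girth problem: how few vertices can a graph of given degree and girth have?

The general obstruction to such graphs is the Moore bound, obtained by counting the vertices of a breadth-first search tree. In this paper we show that there is a second, arithmetic obstruction, whose effect can be exponential in the girth. As far as we know, this is the first improvement of the Moore bound for general graphs by more than an additive constant.

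\medskip
\noindent\textbf{Key definitions.} Throughout, $d\ge3$ and $q=d-1$. The Moore bound is
$$
M(d,2r+1)=1+d(1+q+\dots+q^{r-1}),\qquad M(d,2r+2)=2(1+q+\dots+q^r)\;.
$$
Let $n(d,g)$ be the smallest order of a graph with minimum degree at least $d$ and girth at least $g$. Let $N(d,r)$ be the largest order of a graph with maximum degree at most $d$ and diameter at most $r$. The \emph{excess} $n(d,g)-M(d,g)$ and the \emph{defect} $M(d,2r+1)-N(d,r)$ are both nonnegative.

\medskip
\noindent\textbf{The question of Bermond and Bollob\'as.} By theorems of Feit and Higman~\cite{fh}, Bannai and Ito~\cite{bi73} and Damerell~\cite{dam}, for $g\ge5$ the excess can vanish only if $g\in\{5,6,8,12\}$. Later work, including that of Bannai and Ito~\cite{bi81} and Biggs and Ito~\cite{bigi}, excludes particular small values of the excess and the defect; see the surveys~\cite{ej,ms}. For constructions we refer to~\cite{luw,lw,egj}.

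Bermond and Bollob\'as~\cite{bb} asked whether the defect is unbounded, and the same question has been asked about the excess. Positive answers are known within the class of vertex-transitive graphs~\cite{biggs,fj18,ejms}. For general graphs, Filipovski and Jajcay~\cite{fj21} showed that a bounded defect would produce infinite families of Ramanujan graphs.

\medskip
\noindent\textbf{Girth seven and diameter three.} A simple case of our method already answers both questions. It uses only the fact that $\det(2A+I)$ is odd for an integer matrix $A$.

\begin{proposition}\label{prop:seven}
There is a constant $c>0$ such that for every large enough $d$,
$$
n(d,7)\ge M(d,7)+cd\qquad\text{and}\qquad N(d,3)\le M(d,7)-c\sqrt d\;.
$$
\end{proposition}

\noindent\textbf{Even girth.} Our main result concerns $\F_r$--free graphs. It is uniform in the degree.

\begin{theorem}\label{thm:exp}
There are absolute constants $t$ and $C$ with the following property. Suppose that $r+1$ has at least $t$ distinct prime divisors not exceeding $P$, and that $r\ge CP^2\log r$. Then for every $d\ge3$,
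$$
n(d,2r+2)>M(d,2r+2)+(d-1)^{r/(CP^2)}\;.
$$
\end{theorem}

\begin{corollary}\label{cor:exp}
There are absolute constants $g_0$ and $\gamma>0$ such that for every $d\ge3$ and every positive multiple $g$ of $g_0$,
$$
n(d,g)>M(d,g)+M(d,g)^{\gamma}\;.
$$
Moreover, if $\ell(g)\to\infty$, then for all even $g$ outside a set of density zero and for every $d\ge3$,
$$
n(d,g)>M(d,g)+(d-1)^{g/\ell(g)}\;.
$$
\end{corollary}

In the notation of~\cite{fkp}, taking $K_{\Delta+1}$ as the host gives $h(\Delta,\Delta,\F_r)<d$ whenever $g_0\mid 2r+2$ and $\Delta+1\le M+M^\gamma$, where $M=M(d,2r+2)$.

\medskip
\noindent\textbf{Arbitrary girth and diameter.} Our second theorem has no condition on parity or divisors, but it gives no rate.

\begin{theorem}\label{thm:all}
For every $d\ge3$,
$$
\lim_{g\to\infty}\big(n(d,g)-M(d,g)\big)=\infty\qquad\text{and}\qquad
\lim_{r\to\infty}\big(M(d,2r+1)-N(d,r)\big)=\infty\;.
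$$
\end{theorem}

The polynomial identities from which we start are classical. So is the use of the fact that conjugate eigenvalues have equal multiplicities~\cite{fh,bi73,dam}. Bang, Dubickas, Koolen and Moulton~\cite{bdkm} combined this fact with results on algebraic integers in short intervals in their work on distance-regular graphs. Our graphs are not distance-regular and may have very many distinct eigenvalues. We control these by product inequalities of the kind used by Fekete~\cite{fek} and L\"uck~\cite{luck}.

The main difficulty is that such inequalities say nothing about eigenvalues that coincide exactly. For Theorem~\ref{thm:exp} we avoid coincidences by rotating the spectrum by a root of unity. For Theorem~\ref{thm:all} we account for them by describing the sparse matrices that commute with the adjacency matrix.

\medskip
\noindent\textbf{Outline.} Section~\ref{sec:tools} contains the tools and the proof of Proposition~\ref{prop:seven}. Theorem~\ref{thm:exp} and Corollary~\ref{cor:exp} are proved in Section~\ref{sec:exp}, and Theorem~\ref{thm:all} in Section~\ref{sec:all}. Section~\ref{sec:conc} discusses what remains open.

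\section{Preliminaries}\label{sec:tools}

Logarithms are natural, $J$ is the all-ones matrix, and $\mu_m$ is the group of $m$-th roots of unity. Sums over multisets are taken with multiplicity.

\subsection{Useful definitions}

We consider graphs on $n$ vertices of three types:
\begin{itemize}
\item[(a)] minimum degree at least $d$ and girth at least $2r+1$;
\item[(b)] maximum degree at most $d$ and diameter at most $r$;
\item[(c)] minimum degree at least $d$ and girth at least $2r+2$.
\end{itemize}
Let $e=|n-M|$, where $M=M(d,2r+1)$ for (a) and (b), and $M=M(d,2r+2)$ for (c). Rooting the Moore tree at a vertex of degree different from $d$, or at an edge containing it, gives $e\ge q^{r-1}$. We will always have $e<q^{r-1}$, so our graphs are $d$-regular. Let $A$ be the adjacency matrix.

Define $U_{-1}=0$, $U_0=1$ and $U_{j+1}=xU_j-qU_{j-1}$, so that
$$
U_j\big(\sqrt q\,(z+z^{-1})\big)=q^{j/2}\,\frac{z^{j+1}-z^{-j-1}}{z-z^{-1}}\;.
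$$
Let $F_0=1$ and $F_j=U_j-U_{j-2}$ for $j\ge1$. It is standard that $F_j(A)$ counts the non-backtracking walks of length $j$. For types (a) and (b) put
$$
\psi=F_0+\dots+F_r=U_r+U_{r-1}\;,
$$
and for type (c) put
$$
\psi=d(F_0+\dots+F_r)+F_{r+1}=(x+d)U_r\;.
$$
Finally, let $E$ be $J-\psi(A)$, $\psi(A)-J$ and $dJ-\psi(A)$ for types (a), (b) and (c), respectively.

\begin{lemma}\label{lem:E}
The matrix $E$ is symmetric, has nonnegative integer entries and commutes with $A$. Its row sums are $e$ for types (a) and (b), and $de$ for type (c).
\end{lemma}
\begin{proof}
Two vertices are joined by at most one non-backtracking walk of length at most $r$ in type (a), and by at least one in type (b). In type (c), two vertices at distance at most $r$ are joined by exactly one non-backtracking walk of length at most $r+1$. Any other pair is joined by at most $d$ such walks, since their first edges differ. The row sums are found by evaluating $\psi(d)$.
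\end{proof}

If $\lambda$ is an eigenvalue of $A$ on $\mathbf 1^\perp$, then the corresponding eigenvalue of $E$ is $\eta(\lambda)=\pm\psi(\lambda)$, with a sign depending only on the type. In particular, $|\psi(\lambda)|$ is at most the row sum of $E$.

We also need the Kesten--McKay density~\cite{mck} in the variable $x=2\sqrt q\cos\theta$:
\begin{equation}\label{eq:w}
w(\theta)=\frac{2dq\sin^2\theta}{d^2-4q\cos^2\theta}=\sum_{j\in\mathbb Z}a_j\,\mathrm e^{ij\theta}\;.
\end{equation}
Here $a_0=1$, $a_j=0$ for odd $j$, and $a_j=-(q-1)/(2q^{|j|/2})$ for even $j\ne0$. Note that $0\le w\le2$, $a_2\le-1/4$ and $|a_j|\le2^{-|j|/2}$.

\subsection{Arithmetic tools}

A finite multiset of algebraic numbers is \emph{stable} if it is invariant under all automorphisms of $\overline{\mathbb Q}$. The spectrum of an integer matrix is an example.

\begin{lemma}\label{lem:prod}
The product of the nonzero elements of a stable multiset of algebraic integers has absolute value at least $1$. Hence, if all the elements have absolute value at most $B\ge1$, and $0<\tau<1$, then the proportion of elements $y$ with $0<|y|\le\tau$ is at most $\log B/\log(1/\tau)$.
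\end{lemma}
\begin{proof}
The product is a nonzero algebraic integer, and it is rational. For the second statement, take logarithms.
\end{proof}

We use two more standard facts. First, every probability measure $\nu$ on $[-2\sqrt q,2\sqrt q]$ satisfies
\begin{equation}\label{eq:cap}
\iint\log|x-y|\,d\nu(x)\,d\nu(y)\le\tfrac12\log q\;,
\end{equation}
because this interval has logarithmic capacity $\sqrt q$. Second, let $m$ be a product of two distinct primes, and let $c_m(j)$ be the sum of $\xi^j$ over the primitive $m$-th roots of unity $\xi$. For $j\ge1$ this is an integer with $|c_m(j)|\le j$, and $c_m(j)=1$ if $\gcd(j,m)=1$.

\subsection{Proof of Proposition~\ref{prop:seven}}

Consider a graph of type (a) or (b) with $r=3$. We may assume that $e\le q/2$. Here $\psi=x^3+x^2-q(2x+1)$. Thus every eigenvalue $\lambda$ on $\mathbf1^\perp$ either equals $\pm\sqrt{2q}+O(1)$ or lies in $(-1,0)$. In the second case,
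$$
|2\lambda+1|\le\frac{1+|\eta(\lambda)|}{q}\;.
$$
Since $\tr A^2=dn$, each of the two cases accounts for a proportion $1/2+O(q^{-1/2})$ of the eigenvalues. Write $\tr E^2=b^2n$. The integer $\det(2A+I)$ is odd, so the inequality of arithmetic and geometric means gives
$$
1\le|\det(2A+I)|^{1/n}=O\left(q^{1/4}\Big(\frac{1+b}{q}\Big)^{1/2}\right)\;.
$$
Hence $b=\Omega(\sqrt q)$. In type (a) the entries of $E$ are $0$ or $1$, so $e=b^2$. In type (b) we have $e\ge b$.\qed

\section{Graphs with even girth and exponential excess}\label{sec:exp}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
Fix an integer $j_0\ge2$ with $3\sum_{j>j_0}j2^{-j/2}<1/32$. Let $k$ and $C$ be large absolute constants, and let $t=k+j_0$. The implicit constants in this proof are absolute and do not depend on $k$ or $C$. Set
$$
h=r+1,\qquad\delta=\frac1{CP^2},\qquad\eps=q^{-h/2+2\delta h}\;.
$$
Then $h\ge k$ and $\delta h\ge\log r\ge7$. Suppose that there is a graph of type (c) with $e\le q^{\delta h}$.

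Let $\mathcal A$ be the stable multiset of the $2n$ roots of $\det(X^2I-XA+qI)$, and let $Z=\mathcal A/\sqrt q$. Thus each eigenvalue $\lambda=\sqrt q\,(z+z^{-1})$ contributes $z$ and $z^{-1}$ to $Z$.

\medskip
\noindent\textbf{Step 1: the distribution of $Z$.}
By the girth condition, for $0\le j<2h$ the trace of $U_j(A)=F_j(A)+F_{j-2}(A)+\cdots$ is $n$ if $j$ is even and $0$ if $j$ is odd. Since $q^{j/2}(z^j+z^{-j})=U_j(\lambda)-qU_{j-2}(\lambda)$ for $j\geq1$, we get
\begin{equation}\label{eq:mom}
\frac1{2n}\sum_{z\in Z}z^j=a_j\qquad(|j|<2h)\;.
\end{equation}

Call $z$ \emph{special} if it comes from the eigenvector $\mathbf1$ or from an eigenvalue below $-(d+2\sqrt q)/2$, and \emph{ordinary} otherwise. If $z$ is ordinary, then $\lambda+d\ge d/40$ and $|(\lambda+d)U_r(\lambda)|\le de$. As $|z-z^{-1}|\le d/\sqrt q$ and $40d\le q^7$, it follows that
$$
|z^h-z^{-h}|\le40\,d\,e\,q^{-h/2}\le\eps\;.
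$$
Now $z$ is real or has modulus $1$. So it lies within distance $\eps$ of a unique $\omega(z)\in\mu_{2h}$.

A special $z$ is real and satisfies $\max\{|z|,|z|^{-1}\}\ge5/4$. By~\eqref{eq:mom} with $j=2h-2$, the sum of $z^{2h-2}$ over the special elements is at most $4n$. Therefore
$$
\sum_{z\text{ special}}\big(1+|z|^h+|z|^{-h}\big)=O\big(n(4/5)^h\big)\;.
$$
So for $|j|\le h$ we may discard the special elements in~\eqref{eq:mom} and replace each ordinary $z$ by $\omega(z)$, with an error $O((4/5)^h)$. Write $w(\omega)$ for $w(\arg\omega)$. Fourier inversion on $\mu_{2h}$ gives
\begin{equation}\label{eq:count}
\#\{z\text{ ordinary}:\ \omega(z)=\omega\}=\frac nh\big(w(\omega)+O(h^{-2})\big)\qquad(\omega\in\mu_{2h})\;.
\end{equation}
In particular, every element of $Z$ has multiplicity at most $3n/h$.

\medskip
\noindent\textbf{Step 2: the choice of a rotation.}
Let $N$ be the product of $k$ distinct prime divisors of $h$ lying in $(j_0,P]$. Then $N/\varphi(N)\le k+1$. Partition $\mathcal A$ into classes, two elements being in the same class if their ratio lies in $\mu_N$. A class is \emph{large} if it has more than $k^{3/2}n/h$ elements, counted with multiplicity. Automorphisms of $\overline{\mathbb Q}$ permute the large classes. We claim that these classes contribute little to the first moments in~\eqref{eq:mom}.

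For a class $\mathcal C$, pick $\alpha\in\mathcal C$ and let $f_{\mathcal C}(\xi)$ be the multiplicity of $\xi\alpha$, for $\xi\in\mu_N$. The number
$$
S_{\mathcal C}(j)=\Big|\sum_{\xi\in\mu_N}f_{\mathcal C}(\xi)\xi^j\Big|
$$
does not depend on the choice of $\alpha$. For each unit $u$ modulo $N$ there is an automorphism acting on $\mu_N$ by $\xi\mapsto\xi^u$. It maps $\mathcal C$ to a class $\mathcal C'$ with $S_{\mathcal C'}(j)=S_{\mathcal C}(uj)$.

Let $1\le j\le j_0$, so that $j$ is a unit modulo $N$. Averaging over $u$ and applying the Cauchy--Schwarz inequality and Parseval's identity, we obtain
$$
\sum_{\mathcal C\text{ large}}S_{\mathcal C}(j)
\le\sum_{\mathcal C\text{ large}}\Big(\frac N{\varphi(N)}\sum_\xi f_{\mathcal C}(\xi)^2\Big)^{1/2}
\le\sum_{\mathcal C\text{ large}}\Big((k+1)\frac{3n}h|\mathcal C|\Big)^{1/2}=O(k^{-1/4}n)\;.
$$
Let $Y\subseteq Z$ correspond to the classes that are not large, so that $\sqrt q\,Y$ is stable. The elements of a class have the same modulus, so they are all ordinary or all special. Together with Step~1, this shows that
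\begin{equation}\label{eq:y}
y_j:=\frac1{2n}\sum_{z\in Y\text{ ordinary}}\re\omega(z)^j=a_j+O(k^{-1/4})\qquad(1\le j\le j_0)\;.
\end{equation}
For larger $j$ we only use $|y_j|\le1$.

There are at most $2k^{3/2}n^2/h$ triples $(\xi,z,z')\in\mu_N\times Y\times Z$ with $z'=\xi z$. The number $N$ has $\binom k2$ divisors that are products of two primes. So we can choose such a divisor $m$ for which
\begin{equation}\label{eq:coinc}
\#\{(\xi,z,z'):\ \xi\text{ has order }m,\ z\in Y,\ z'\in Z,\ z'=(\xi z)^{\pm1}\}=O(k^{-1/2}n^2/h)\;.
\end{equation}

\noindent\textbf{Step 3: a product that is too small.}
For $\xi$ of order $m$, $z\in Y$ and $z'\in Z$, put
$$
D(\xi,z,z')=\sqrt q\,\Big(z'+\frac1{z'}-\xi z-\frac1{\xi z}\Big)=\sqrt q\,\frac{(z'-\xi z)(z'\xi z-1)}{z'\xi z}\;.
$$
With $\alpha=\sqrt q\,z$ and $\alpha'=\sqrt q\,z'$, this is $\alpha'+q/\alpha'-\xi\alpha-\xi^{-1}q/\alpha$. Hence these numbers form a stable multiset of algebraic integers, and Lemma~\ref{lem:prod} gives
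\begin{equation}\label{eq:pos}
\sum_{D(\xi,z,z')\ne0}\log|D(\xi,z,z')|\ge0\;.
\end{equation}

We bound this sum from above. Let $\sigma=1-1/h$. For $v\in\mu_{2h}$ we have $|1-\sigma v|^2=h^{-2}+\sigma|1-v|^2$. Thus $|1-v|+3\eps$ is at most $(1+O(1/h))|1-\sigma v|$ if $v\ne1$, and it equals $3\eps h|1-\sigma v|$ if $v=1$.

Let $z$ and $z'$ be ordinary, and write $\omega=\xi\omega(z)$ and $\omega'=\omega(z')$. Both lie in $\mu_{2h}$, because $m\mid h$. It follows that $\log|D|\le\Phi+O(1/h)$, where
$$
\Phi=\tfrac12\log q+\log|1-\sigma\omega'/\omega|+\log|1-\sigma\omega'\omega|
+\big(1_{\omega'=\omega}+1_{\omega'\omega=1}\big)\log(3\eps h)\;.
$$
Observe that $\Phi\ge2\log(3\eps)\ge-h\log q$.

Expanding the logarithm and using~\eqref{eq:w}, we find
$$
\frac1{2h}\sum_{\omega'\in\mu_{2h}}w(\omega')\log|1-\sigma\omega'\omega^{\pm1}|
=-\sum_{j\ge1}\frac{\sigma^j}j\re\omega^j\sum_{i\equiv j\ (2h)}a_i
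=-\sum_{j\ge1}\frac{\sigma^j}ja_j\re\omega^j+O(1/h)\;.
$$
Indeed, a term with $i\ne j$ has $j\ge h$ or $|i|\ge h$, and these terms sum to $O(1/h)$. Also $h^{-1}\log(3\eps h)=-\frac12\log q+O(\delta\log q)$. So, by~\eqref{eq:count},
\begin{align*}
\frac1{2n}\sum_{z'\text{ ordinary}}\Phi
&=\tfrac12\big(1-w(\omega)\big)\log q-2\sum_{j\ge1}\frac{\sigma^j}ja_j\re\omega^j+O(\delta\log q)\\
&=\Big(\sum_{j\ge1}b_j\re\omega^j+O(\delta)\Big)\log q\;,
\end{align*}
where $b_j=-a_j\big(1+2\sigma^j/(j\log q)\big)$. These coefficients satisfy $|a_j|\le b_j\le3|a_j|$.

Now sum over the ordinary $z\in Y$ and over the at most $P^2$ values of $\xi$. The triples with $D=0$ are absent from~\eqref{eq:pos}. Adding their values of $\Phi$ costs at most $h\log q$ each, and they are counted by~\eqref{eq:coinc}. The triples containing a special element have $|D|\le2d$, and there are $O(P^2n^2(4/5)^h)$ of them. Dividing~\eqref{eq:pos} by $4n^2\log q$, we arrive at
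$$
0\le\sum_{j\ge1}b_jc_m(j)y_j+O(\delta P^2)+O(k^{-1/2})\;.
$$

For $j\le j_0$ we have $c_m(j)=1$. By~\eqref{eq:y}, these terms contribute at most $-a_2^2+O(k^{-1/4})$. The terms with $j>j_0$ contribute less than $1/32$. Hence
$$
0\le-\frac1{16}+\frac1{32}+O(k^{-1/4})+O(1/C)\;,
$$
which is false when $k$ and $C$ are large.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exp}]
For the first statement, let $P$ be the $t$-th prime, and let $g_0/2$ be a large multiple of the first $t$ primes. Since $M(d,2r+2)\le q^{2r}$ for $r\ge2$, we may take $\gamma=1/(2CP^2)$.

For the second statement, recall that the sum of the reciprocals of the primes diverges. So the density of the integers with fewer than $t$ prime divisors up to $P$ tends to $0$ as $P\to\infty$. For each fixed $P$, Theorem~\ref{thm:exp} gives the required bound for all the other large enough values of $g/2$.
\end{proof}

\section{Graphs with bounded excess or bounded defect}\label{sec:all}

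Suppose that Theorem~\ref{thm:all} fails for some $d$. Then there is a sequence of $d$-regular graphs of one of the three types with $r\to\infty$, in which the row sum of $E$ is a constant $s$. We pass to subsequences freely. In this section, implicit constants may depend on $d$ and $s$.

The girth tends to infinity in type (b) as well. Indeed, a cycle of length $\ell\le r$ gives at least $q^{r-\ell}$ non-backtracking walks of length $r$ from one of its vertices that are not paths, so $q^{r-\ell}\le e$.

We need two lemmas. Let $P_0=1$ and $P_j=F_j/\sqrt{dq^{j-1}}$ for $j\ge1$. As the girth tends to infinity, these polynomials are orthonormal for the functional $\Phi\mapsto\lim\tr\Phi(A)/n$.

\begin{lemma}\label{lem:model}
Along a subsequence, there are symmetric nonnegative integer $n\times n$ matrices $H_0,\dots,H_s$ with row sums at most $s$ for which the following holds. Let $H(x)=\sum_jF_j(x)H_j$. For every integer $a\ge0$, the polynomial $\tr H(x)^a/n$ converges to a polynomial $R_a=\sum_jc_{a,j}P_j$, and for every fixed $j$,
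$$
\frac1n\tr\big(E^aP_j(A)\big)\to c_{a,j}\;.
$$
\end{lemma}

\begin{proof}
Let $S(v)$ be the support of row $v$ of $E$. The nonnegative matrices $E$ and $F_m(A)$ commute, and so we have the following property.
\begin{itemize}
\item[$(*)$] If a non-backtracking walk of length $m$ joins $v$ to $v'$, then every vertex of $S(v')$ is joined to some vertex of $S(v)$ by a non-backtracking walk of length $m$.
\end{itemize}

Let $p_j$ be the proportion of vertices $v$ such that $S(v)$ contains two vertices at distance $j$. Then $\sum_jp_j\le s^2$, and we may assume that each $p_j$ converges. Let $L\to\infty$ so slowly that, with $m=L^2$, the girth exceeds $100m$ and $\sum_{j\le10m}|p_j-\lim p_j|\to0$.

Call $v$ \emph{good} if no distance within $S(v)$ lies in $(L,10m]$. All but $o(n)$ vertices are good. If $v$ is good, then $S(v)$ splits into \emph{clumps} of diameter at most $L$, at mutual distance more than $10m$. For fixed $j$, the proportion of vertices having a clump of diameter more than $j$ is at most $\sum_{i>j}\lim p_i+o(1)$.

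\smallskip
\emph{The clumps move isometrically.} Take a uniformly random non-backtracking walk $v_0,\dots,v_m$. With probability $1-o(1)$, both $v_0$ and $v_m$ are good; assume this. For a clump $S_0$ of $v_0$, let $S_i$ be the part of $S(v_i)$ within distance $m$ of $S_0$. By $(*)$, these sets partition $S(v_i)$ as $S_0$ varies, and they are its clumps whenever $v_i$ is good. Moreover, every vertex of $S_i$ has a neighbor in $S_{i+1}$, and conversely.

The sets $S_i$ lie in a ball that is a tree. Let $o_i$ be the center of $S_i$, which is a vertex or the midpoint of an edge, and let $\rho_i$ be its radius. Every point $o$ of the tree satisfies $\max_{y\in S_i}\dist(o,y)=\dist(o,o_i)+\rho_i$. Using this at $o_i$ and $o_{i+1}$, we get
\begin{equation}\label{eq:lip}
\dist(o_i,o_{i+1})+|\rho_i-\rho_{i+1}|\le1\;.
\end{equation}
On the other hand, $(*)$ gives $\dist(o_0,o_m)\ge m-L$. All these distances are multiples of $1/2$. By the triangle inequality, $\dist(o_{i-1},o_{i+1})=2$ for all but at most $4L=o(m)$ indices $i$.

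Each triple $v_{i-1},v_i,v_{i+1}$ is a uniformly random path of length two. So all but $o(n)$ vertices $v$ have the following property: $v$ and its neighbors are good, and for each clump $S$ of $v$, the corresponding clumps of its $d$ neighbors have centers at pairwise distance $2$. By~\eqref{eq:lip} and since $d\ge3$, the center of $S$ is then a vertex, those $d$ centers are its neighbors, and all the radii agree.

Fix $K$. For all but $o(n)$ vertices $v$, each clump of $v$ therefore defines an isomorphism $f$ from the ball $B(v,K)$ onto $B(f(v),K)$. The corresponding clump of $u\in B(v,K)$ has center $f(u)$, and its radius $\rho$ does not depend on $u$.

\smallskip
\emph{The clumps are radial.} Put $X(u,u')=E(u,f(u'))$ for $u,u'\in B(v,K)$. This kernel vanishes when $\dist(u,u')>\rho$, and it commutes with $A$ in the interior of the ball. For a path $u_0,\dots,u_{\rho+1}$, the identity $(AX)(u_0,u_{\rho+1})=(XA)(u_0,u_{\rho+1})$ reads
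$$
X(u_1,u_{\rho+1})=X(u_0,u_\rho)\;.
$$
Since $d\ge3$, any two directed paths of length $\rho$ in a ball are connected by such shifts, without leaving the ball by more than $O(\rho+1)$. Thus $X$ is constant on the pairs at distance $\rho$ in a slightly smaller ball. Subtracting this multiple of $F_\rho(A)$ and repeating, we see that $X(u,u')$ depends only on $\dist(u,u')$ within $B(v,K-O(\rho^2+1))$.

If $K$ is large in terms of $\rho$, the clump contains a whole sphere of radius $\rho$, and so $\rho\le s$. Recall that clumps of large radius are rare. We conclude that, for every fixed $K$ and all but $o(n)$ vertices $v$, every clump of $v$ has radius at most $s$ and its kernel $X$ is a function of the distance on $B(v,K)$. Call this function the \emph{profile} of the clump.

A given vertex is within distance $s$ of $S(v)$ for only $O(1)$ vertices $v$. So for all but $o(n)$ choices of $v$, the same conclusion holds at every center $y$ of a clump of $v$. Since $E$ is symmetric, $y$ then has a clump centered at $v$ with the same profile. For the pairs $(v,y)$ related in this symmetric way, let $H_j(v,y)$ be the value of the profile at $j$. Set all other entries to $0$. Outside $o(n)$ rows we have
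\begin{equation}\label{eq:dec}
E=\sum_jH_jF_j(A)\qquad\text{and}\qquad H_jA=AH_j\;.
\end{equation}

\emph{The traces factorize.} Let $W$ be a fixed product of the matrices $H_j$. We claim that $\tr(WF_\ell(A))=o(n)$ for every fixed $\ell\ge1$. Otherwise, for some $\beta>0$ and along a subsequence, at least $\beta n$ vertices $v$ have $W(v,y)>0$ for some $y$ at distance $\ell$ from $v$.

Fix $i\ge1$. For all but $o(n)$ of these $v$, composing the isomorphisms above gives an isomorphism $f:B(v,i)\to B(y,i)$ with $f(v)=y$ and $W(u,f(u))>0$ for all $u$. At least $(d-2)q^{i-1}$ of the $dq^{i-1}$ vertices $u$ at distance $i$ from $v$ satisfy $\dist(u,f(u))=\ell+2i$. By double counting, at least $(\beta/3-o(1))n$ rows of $W$ have a positive entry at distance $\ell+2i$. This holds for every fixed $i$, whereas the row sums of $W$ are bounded. This contradiction proves the claim.

It follows that $\tr(W\Phi(A))/n=(\tr W/n)(\tr\Phi(A)/n)+o(1)$ for every fixed polynomial $\Phi$. All our matrices have bounded row and column sums, so we may expand $E^a$ by~\eqref{eq:dec}, with errors in only $o(n)$ rows. The lemma follows on passing to a subsequence along which every $\tr W/n$ converges.
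\end{proof}

For $x\in[-d,d]$, the symmetric matrix $H(x)$ has bounded norm. By Lemma~\ref{lem:model}, its spectral distribution converges to the probability measure $\nu_x$ with moments $R_a(x)$. The convergence is uniform in $x$ in the Wasserstein (earth mover's) distance, which we use to compare measures from now on.

\begin{lemma}\label{lem:clusters}
Every eigenvalue of $A$ is within $O(q^{-r/2})$ of a root of $(x-d)\psi$; the eigenvalues near one root form a \emph{cluster}. The roots other than $\pm d$ are $x_i=2\sqrt q\cos\theta_i$ for $1\le i\le r$, where $\theta_i=\pi i/r+O(1/r)$. There are $r-o(r)$ \emph{typical} indices $i$ for which, uniformly,
\begin{enumerate}
\item the cluster at $x_i$ contains $(1+o(1))w(\theta_i)n/r$ eigenvalues, and
\item the distribution of $\eta(\lambda)$ over this cluster is within $o(1)$ of $\nu_{x_i}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0<\theta<\pi$ we have
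\begin{equation}\label{eq:psi}
\psi(2\sqrt q\cos\theta)=q^{(r-1)/2}\,b(\theta)\,\frac{\sin(r\theta+\phi(\theta))}{\sin\theta}\;.
\end{equation}
In types (a) and (b), $b$ and $\phi$ are the modulus and the argument of $1+\sqrt q\,\mathrm e^{i\theta}$. In type (c), $b=\sqrt q\,(d+2\sqrt q\cos\theta)$ and $\phi=\theta$. In all cases $b$ is bounded away from $0$, and $\phi$ increases smoothly from $0$ to $\pi$.

For $|x|\ge2\sqrt q$ we have $|U_r(x)|\ge\sqrt q\,|U_{r-1}(x)|$ and $|U_r(x)|\ge q^{r/2}$. Since $|\psi(\lambda)|\le s$ on $\mathbf1^\perp$, the first two assertions follow. The root $-d$ occurs only in type (c), and its cluster lies within $O(q^{-r})$ of it.

Let $\ell=\deg\psi$. In type (c), divide $P_{r+1}$ by $\sqrt d$ for the rest of this proof. The polynomial $(x-d)\psi$ equals $F_{r+1}-qF_r$ in types (a) and (b), and $xF_{r+1}-dqF_r$ in type (c). Together with the three-term recurrence, this shows that the vectors $(P_0(x_i),\dots,P_\ell(x_i))$ are eigenvectors of one symmetric tridiagonal matrix, with distinct eigenvalues $x_i$. Here $x_i$ runs over all $\ell+1$ roots, including the trivial ones.

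Put $\kappa_i=1/\sum_{j\le\ell}P_j(x_i)^2$. Then the matrix $(\sqrt{\kappa_i}P_j(x_i))$ is orthogonal, and in particular $\sum_i\kappa_i=1$. For $1\le j\le r$,
$$
P_j(2\sqrt q\cos\theta)=\frac{q\sin(j+1)\theta-\sin(j-1)\theta}{\sqrt{dq}\,\sin\theta}\;.
$$
Hence $\kappa_i=(1+o(1))w(\theta_i)/r$ when $\theta_i$ stays in a compact subset of $(0,\pi)$.

Fix $a\ge0$, set $\eta(d)=s$, and let
$$
u_i=\frac1n\sum_{\lambda\text{ near }x_i}\eta(\lambda)^a-\kappa_iR_a(x_i)\;.
$$
Replacing an eigenvalue by its root changes each $P_j$, $j\le\ell$, by $O(r^3q^{-r/2})$. By orthogonality,
$$
\sum_i\frac{u_i^2}{\kappa_i}=\sum_{j\le\ell}\Big(\sum_iu_iP_j(x_i)\Big)^2
=\sum_{j\le\ell}\Big(\frac1n\tr\big(E^aP_j(A)\big)-c_{a,j}+O_a(r^3q^{-r/2})\Big)^2\;.
$$
For $j\le\ell$ the entries of $F_j(A)$ are at most $d+s$, so $\tr(E^aP_j(A))/n=O_a(q^{-j/2})$. By Lemma~\ref{lem:model} and dominated convergence, the last sum tends to $0$. Thus $\sum_i|u_i|=o(1)$ by the Cauchy--Schwarz inequality.

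The case $a=0$ gives the sizes of all but $o(r)$ clusters, and the cases $a\ge1$ give their moments. A diagonal argument over $a$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Write $m(\lambda)$ for the multiplicity of $\lambda$. Since $w$ has mean $1$, the typical clusters contain $n-o(n)$ eigenvalues. Each of them contains at most $3n/r$.

\medskip
\noindent\textbf{Step 1: many eigenvalues have large multiplicity.}
Choose two of the $n$ eigenvalues, $\lambda$ and $\lambda'$, independently and uniformly at random. By Lemma~\ref{lem:prod}, the expectation of $1_{\lambda\ne\lambda'}\log|\lambda-\lambda'|$ is nonnegative.

By Lemma~\ref{lem:clusters}, the spectral distribution of $A$ converges to a measure on $[-2\sqrt q,2\sqrt q]$, and the probability that $\lambda$ and $\lambda'$ share a cluster tends to $0$. Truncating the logarithm from below and using~\eqref{eq:cap}, we see that the pairs in different clusters contribute at most $\frac12\log q+o(1)$. Distinct eigenvalues in one cluster have $\log|\lambda-\lambda'|\le-\frac r2\log q+O(1)$. Therefore
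$$
\Pr(\lambda\ne\lambda'\text{ and they share a cluster})\le\frac{1+o(1)}r\;.
$$

However, they share a typical cluster with probability $(\sum_ja_j^2+o(1))/r\ge(9/8-o(1))/r$. So $\sum m(\lambda)^2\ge(1/8-o(1))n^2/r$, where the sum is over the distinct eigenvalues in typical clusters. Each of these has $m(\lambda)\le3n/r$. Hence, for some absolute constant $c>0$, the set
$$
\Lambda=\{\lambda:\ m(\lambda)\ge cn/r\}
$$
satisfies $cr\le|\Lambda|\le r/c$. This set is stable, and all but $o(r)$ of its elements lie in typical clusters.

\medskip
\noindent\textbf{Step 2: these multiplicities are proportional to $w$.}
For all complex $x$, the eigenvalues of $H(x)$ are $O((1+|x|)^s)$. So the divisors of $\det(yI-H(x))$ in $\mathbb Z[x,y]$ that are monic in $y$ and have degree at most $4/c$ in $y$ have bounded degrees and bounded coefficients. Let $\mathcal Q$ be the finite set of all irreducible polynomials arising in this way from the graphs of our sequence.

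Let $\eps>0$ be small, and let $\tau>0$ be small in terms of $\eps$. Fix one graph of the sequence, with $n_0$ vertices, whose matrix $H(x)$ has spectral distribution within $\eps\tau$ of $\nu_x$ for all $x\in[-d,d]$. From now on $H$ denotes this fixed matrix, while $r\to\infty$. Factor
$$
\det(yI-H(x))=\prod_lQ_l(x,y)^{n_l}
$$
into distinct irreducible polynomials in $\mathbb Z[x,y]$, monic in $y$. For all but finitely many $x$, the polynomial $\prod_lQ_l(x,\cdot)$ has only simple roots. Below, \emph{most} means all but a proportion $O(\sqrt\eps)$ of $\Lambda$, for large $r$. Implicit constants do not depend on $\eps$, $\tau$ or $H$ unless indicated.

The numbers $\eta(\lambda)-y$, where $\lambda\in\Lambda$ and $y$ runs over the spectrum of $H(\lambda)$, form a bounded stable multiset of algebraic integers. By Lemma~\ref{lem:prod}, a proportion at most $\eps^2$ of them have absolute value in $(0,2\tau]$. So for most $\lambda$, at most $\eps n_0$ eigenvalues $y$ of $H(\lambda)$ satisfy $0<|y-\eta(\lambda)|\le2\tau$.

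Let $p(\lambda)n_0$ be the multiplicity of $\eta(\lambda)$ as an eigenvalue of $H(\lambda)$. Let $T(\lambda)$ be the multiset of the eigenvalues $\lambda'$ in the cluster of $\lambda$ with $|\eta(\lambda')-\eta(\lambda)|\le\tau$. If this cluster is typical, then the distribution of $\eta$ on it is within $2\eps\tau$ of the spectral distribution of $H(\lambda)$. Consequently, for most $\lambda=2\sqrt q\cos\theta$,
\begin{equation}\label{eq:T}
|T(\lambda)|=\big(p(\lambda)w(\theta)+O(\eps)\big)\frac nr\;.
\end{equation}
Since $|T(\lambda)|\ge cn/r$, we have $p(\lambda)\ge c/4$. For most $\lambda$, exactly one $Q_l$ vanishes at $(\lambda,\eta(\lambda))$, and then $p(\lambda)=n_l/n_0$. As $\sum_ln_l\deg_yQ_l=n_0$, at most $4/c$ indices $l$ occur in this way, and their polynomials $Q_l$ belong to $\mathcal Q$.

Next we show that $T(\lambda)$ consists almost entirely of copies of $\lambda$. Every $\lambda'\in T(\lambda)$ has $Q_l(\lambda',\eta(\lambda'))=O(\tau)$. Apply Lemma~\ref{lem:prod} to the spectra of the integer matrices $Q(A,E)$ with $Q\in\mathcal Q$. If $\tau$ is small enough, then in total at most $\eps^2n$ of their eigenvalues are nonzero and $O(\tau)$. A typical cluster contains at most $3/c$ elements of $\Lambda$. So for most $\lambda$, all but at most $\eps n/r$ elements $\lambda'$ of $T(\lambda)$ satisfy
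\begin{equation}\label{eq:curve}
Q_l(\lambda',\eta(\lambda'))=0=Q_l(\lambda,\eta(\lambda))\;.
\end{equation}

Most $\lambda$ are at distance at least $\eps$ from $\pm2\sqrt q$ and from the finitely many zeros of the discriminants, with respect to $y$, of the members of $\mathcal Q$. For these $\lambda$, the value $|\partial_yQ_l(\lambda,\eta(\lambda))|$ is bounded below in terms of $\eps$. As $\tau$ is small, \eqref{eq:curve} and the mean value theorem give
$$
|\eta(\lambda')-\eta(\lambda)|=O_\eps(|\lambda'-\lambda|)\;.
$$
But $\eta=\pm\psi$, and by~\eqref{eq:psi} we have $|\psi'|=\Omega(q^{r/2})$ between $\lambda$ and $\lambda'$. This forces $\lambda'=\lambda$. By~\eqref{eq:T}, most $\lambda\in\Lambda$ therefore satisfy
\begin{equation}\label{eq:final}
\frac{r\,m(\lambda)}n=p(\lambda)\cdot\frac d2\cdot\frac{4q-\lambda^2}{d^2-\lambda^2}+O(\eps)\;.
\end{equation}
Here $p(\lambda)$ belongs to a fixed set of at most $4/c$ numbers, each at least $c/4$.

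\medskip
\noindent\textbf{Step 3: the conjugates are too close.}
Only finitely many algebraic integers have degree less than $1/\eps$ and all their conjugates in $[-d,d]$. So for large $r$, the set $\Lambda$ contains a complete set of conjugates $\Omega$ with $|\Omega|\ge1/\eps$, at least half of whose elements satisfy~\eqref{eq:final}.

The multiplicity $m$ is constant on $\Omega$. For each value of $p$, equation~\eqref{eq:final} then determines $\lambda^2$ up to an error $O(\eps)$. Hence some interval of length $O(\sqrt\eps)$ contains a proportion at least $c/16$ of $\Omega$. Among the differences $\lambda-\lambda'$ with $\lambda,\lambda'\in\Omega$, a proportion at least $(c/16)^2-\eps$ are thus nonzero and $O(\sqrt\eps)$. These differences form a stable multiset of algebraic integers of absolute value at most $2d$. For small $\eps$, this contradicts Lemma~\ref{lem:prod}.
\end{proof}

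\section{Remarks and open questions}\label{sec:conc}

\begin{enumerate}
\item Our improvements are additive. They do not change the leading term of the Moore bound or the known exponents for $\ex(K_n,\F_r)$. We do not know whether $n(d,g)/M(d,g)$ is unbounded. Our proofs need exponentially narrow clusters, and these are no longer guaranteed when the excess is a constant fraction of $M(d,g)$.

\item The divisors of $r+1$ enter Theorem~\ref{thm:exp} because they supply rotations that permute the clusters. We have no such rotations for odd girth or for the diameter problem. We nevertheless expect the same behavior.
\begin{conjecture}
There is $\gamma>0$ such that, for every $d\ge3$ and all large enough $g$ and $r$, the excess is at least $M(d,g)^\gamma$ and the defect is at least $M(d,2r+1)^\gamma$.
\end{conjecture}

\item Alon, Hoory and Linial~\cite{ahl} proved the Moore bound for graphs of given average degree. It would be interesting to extend Theorem~\ref{thm:exp} to that setting.
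\end{enumerate}

\end{document}
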